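\documentclass[reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{vNthm}{Von~Neumann's Dimension Theorem}
\newtheorem*{EHSthm}{The Elliott--Effros--Handelman--Shen Theorem}
\newtheorem*{mainthm}{Main Theorem}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{problem}{Problem}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\im}{im}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bL}{\boldsymbol{L}}
\newcommand{\pa}{\mathsf{a}}
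\newcommand{\pb}{\mathsf{b}}
\newcommand{\pc}{\mathsf{c}}
\newcommand{\wle}{\preccurlyeq}
\newcommand{\wge}{\succcurlyeq}
\newcommand{\idl}[1]{\langle{#1}\rangle}

\begin{document}

\title[Riesz groups and regular rings]
{Every countable simple Riesz group comes from a regular ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a unit-regular ring $R$, the ordered group $K_0(R)$ measures
dimension in the lattice of principal right ideals of~$R$. It is a
Riesz group with order-unit. The converse is classical for countable
unperforated groups. We prove it, over any countable field, for every
countable Riesz group with order-unit whose ideals are pure subgroups.
In particular, the countable ordered groups that occur as $K_0$ of a
simple unit-regular ring are exactly the countable simple Riesz
groups, with no restriction on torsion or perforation. This solves
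the countable simple case of a 1979 problem of K.\,R. Goodearl. It
also solves the Realization Problem for regular rings for all
countable simple separative monoids.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

Von~Neumann's geometry without points rests on two constructions. One
attaches to a complemented modular lattice a ring of
\emph{coordinates}, and the other attaches to its elements a
\emph{dimension}. Under his continuity axioms, the outcome of the
second construction is completely known \cite{Neum60}.

\begin{vNthm}
An irreducible continuous geometry has a unique normalized dimension
function, and two elements have the same dimension if{f} they are
perspective. The range of this function is either $[0,1]$ or
$\{0,1/n,\dots,1\}$ for some~$n$.
\end{vNthm}

Once continuity is dropped, each construction raises a problem of
characterization. For the first one, F.~Wehrung \cite{WCoord} proved
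that no axiom system, even in $\mathcal{L}_{\infty,\infty}$, describes
the lattices $\bL(R)$ of principal right ideals of regular rings. The
present paper deals with the second one: what can the range of
dimension be in such a lattice?

If $R$ is unit-regular, then two elements of $\bL(R)$ are perspective
if{f} they have the same class in $K_0(R)$, and $K_0(R)$ is a Riesz
group with order-unit $[R]$ (see Section~\ref{S:Riesz} for the
definitions). K.\,R. Goodearl asks in \cite[Open Problem~29]{VNRR}
which ordered groups arise in this way. This is the cancellative part
of the \emph{Realization Problem} \cite{Good95b,Ara09}, which asks
whether every countable conical refinement monoid is isomorphic to
the monoid $V(R)$ of finitely generated projective modules over some
regular ring~$R$. The basic positive result comes from
\cite{Elli76,EHS80}.

\begin{EHSthm}
Every countable unperforated Riesz group with order-unit is
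isomorphic to $K_0(R)$ for an ultramatricial algebra~$R$.
\end{EHSthm}

K.\,R. Goodearl and D.\,E. Handelman \cite{GoHa86} extended this,
with locally matricial algebras, to cardinality~$\aleph_1$, and
F.~Wehrung \cite{WNon} found counterexamples in
cardinality~$\aleph_2$. Goodearl \cite{Good95a} showed that $K_0$ of a
simple unit-regular ring may contain any countable torsion abelian
group. On the side of monoids, realization is known in the purely
infinite simple case \cite{AGP02}, in the finitely generated case
\cite{ABP20}, and for the super adaptable monoids of P.~Ara, J.~Bosa,
L.~Cantier, E.~Pardo, and E.~Vilalta \cite{ABCPV}. The monoids in
these three classes are all unperforated. Simple Riesz groups, on the
other hand, can be badly perforated, even when they are subgroups
of~$\QQ$; see \cite{WEmb,OPP05}. We prove that all the countable ones
occur (Theorem~\ref{T:Main} and Corollary~\ref{C:Simple}).

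\begin{mainthm}
Let $G$ be a countable Riesz group with order-unit~$u$, all of whose
ideals are pure subgroups, and let $k$ be a countable field. Then
there is a countable unit-regular $k$-algebra~$R$ such that
$(K_0(R),[R])\cong(G,u)$. In particular, a countable ordered group is
isomorphic to $K_0$ of a simple unit-regular ring if{f} it is a simple
Riesz group.
\end{mainthm}

The purity assumption holds for simple groups and for unperforated
groups, and it is preserved by finite products and direct limits. We
have not been able to remove it, so the general Realization Problem
is not settled here.

Let us describe the proof. A finite stage of an ultramatricial
algebra consists of finitely many finite-dimensional
representations, with multiplicities in~$G^+$. We keep the
finite-dimensional representations, but we only ask that each
multiplicity have a positive \emph{multiple}. We adjoin complements
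freely, and some of the resulting objects receive a dimension that is
not positive. Theorem~\ref{T:Adjoin} shows that this cannot happen to
an object whose dimension is independent of the choice of the
complement. The dimensions of the other objects can be moved, and
Proposition~\ref{P:Repair} moves them into~$G^+$ by finitely many small
interpolations.

Several ingredients are borrowed. The category of
Section~\ref{S:Adjoin} is a category of pp-pairs \cite{Prest}, and the
passage from a rank function to an additive function on such a
category follows W.~Crawley-Boevey \cite{Craw94}. The weights in
Section~\ref{S:Weights} come from the formula for the noncommutative
rank of a linear matrix, due to P.\,M. Cohn and to M.~Fortin and
C.~Reutenauer \cite{FoRe04}. That formula takes a maximum, which need
not exist in a partially ordered group; we keep the whole poset of
candidates and use the Knaster--Tarski fixed point argument instead.
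Section~\ref{S:Indep} adapts K.~Bongartz's proof \cite{Bong89} of a
theorem of M.~Auslander. The study of free regular algebras through
their finite-dimensional representations goes back to \cite{GMM93}.

We write $\NN$ for the positive integers and $\ZZ^+$ for the
nonnegative integers. Rings are unital, and groups and monoids are
commutative.

\section{Riesz groups}\label{S:Riesz}

Our reference for ordered groups is \cite{POAG}. A \emph{Riesz group}
is a directed partially ordered group~$G$ with \emph{interpolation}:
if $A$ and $B$ are nonempty finite sets with $A\leq B$, then
$A\leq x\leq B$ for some~$x$. Equivalently, the cone $G^+$ is a
refinement monoid. An \emph{ideal} is a directed convex subgroup. The
ideal generated by $x\in G^+$ is
 \[
 \idl{x}=\{z\in G\mid -nx\leq z\leq nx\text{ for some }n\in\NN\},
 \]
and $x$ is an \emph{order-unit} if $\idl{x}=G$. A nonzero group is
\emph{simple} if it has only the two trivial ideals. A subgroup~$I$
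is \emph{pure} if $nG\cap I=nI$ for all $n\in\NN$.

Throughout Sections~\ref{S:Riesz}--\ref{S:Gaps}, $G$ is a Riesz group.
Its quotients by ideals are Riesz groups, and its ideals form a
distributive sublattice of its subgroup lattice
\cite[Chapter~2]{POAG}. Hence the Chinese Remainder Theorem holds:
finitely many pairwise compatible congruences modulo ideals have a
common solution. By refinement, if $e_1$, \dots, $e_r\in G^+$ and
$\bigcap_i\idl{e_i}\neq0$, then the $e_i$ have a common lower bound
$x>0$.

The first lemma is \cite[Lemma~3.1]{WDim}, applied to $z-mx$. It is
also the main tool of the Appendix of \cite{WCoord}.

\begin{lemma}\label{L:Layers}
Let $x\in G^+$ and let $mx\leq z\leq nx$, for integers $m\leq n$. Then
there are $x_m$, \dots, $x_n\in G^+$ such that $x=\sum_jx_j$ and
$z=\sum_jjx_j$.
\end{lemma}

\begin{lemma}\label{L:Multi}
Let $A$ be a nonempty finite subset of~$G$, and let $n_i\in\NN$ and
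$e_i\in G$ for $1\leq i\leq r$. Suppose that every sum of $n_i$
elements of~$A$, with repetitions allowed, lies below~$e_i$. Then
there is $x\geq A$ such that $n_ix\leq e_i$ for all~$i$.
\end{lemma}

\begin{proof}
Fix $i$. By interpolation we can successively choose
$x_{i,1}$, \dots, $x_{i,n_i}\geq A$ in such a way that
$x_{i,1}+\dots+x_{i,j}+s\leq e_i$ whenever $s$ is a sum of $n_i-j$
elements of~$A$. Now interpolate between $A$ and the set of all
the~$x_{i,j}$.
\end{proof}

\begin{lemma}\label{L:Lift}
Let $I$ be an ideal, let $n\in\NN$, and let $e_1$, \dots,
$e_r\in G^+$. If $0\leq x$ and $nx\leq e_i$ hold modulo~$I$ for
all~$i$, then they hold in~$G$ for some element congruent to~$x$
modulo~$I$.
\end{lemma}

\begin{proof}
We may assume that $x\geq0$. There is $p\in I^+$ with
$nx\leq e_1+p$, hence there is $z$ with $0\leq z\leq nx$, $z\leq p$,
and $nx-z\leq e_1$. In the notation of Lemma~\ref{L:Layers}, we get
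$0\leq x-x_0\leq z$ and $nx_0\leq nx-z\leq e_1$. Replace $x$ by~$x_0$
and proceed with $e_2$, \dots,~$e_r$.
\end{proof}

The \emph{weak ordering} of~$G$ is defined by
 \[
 a\wle b,\quad\text{if }na\leq nb\text{ for some }n\in\NN.
 \]
This is a translation-invariant preordering, and finitely many weak
inequalities always have a common witness~$n$. The elements $a$ with
$0\wle a\wle0$ are the torsion elements. For $g\wge0$, we denote by
$\idl{g}$ the ideal $\idl{ng}$, for any $n\in\NN$ with $ng\geq0$. Thus
$\idl{g}\subseteq I$ if{f} $g$ is torsion modulo the ideal~$I$.

\begin{lemma}\label{L:Upper}
Let $g_1$, \dots, $g_s\wge0$, let $N\in\NN$, and let $A$ be a finite
subset of~$G^+$ such that $2Na\wle g_i$ for all $a\in A$ and all~$i$.
Then $A$ has an upper bound $x\in G^+$ such that $Nx\wle g_i$ for
all~$i$.
\end{lemma}

\begin{proof}
We may assume that $0\in A$. Put $r=|A|$ and choose $n$ such that
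$2nNa\leq ng_i$ for all~$a$ and~$i$. A sum of $2rnN$ elements of~$A$,
in which $a$ occurs $m_a$ times, lies below
$\sum_a\lceil m_a/(2nN)\rceil ng_i$, hence below $2rng_i$. Apply
Lemma~\ref{L:Multi}.
\end{proof}

\begin{lemma}\label{L:Critical}
Suppose that there is $a\wge0$ which is not in~$G^+$, but which
satisfies $a\geq0$ modulo every nonzero ideal. Then for all
$e_1$, \dots, $e_r>0$ and all $n\in\NN$, there is $x>0$ such that
$nx\leq e_i$ for all~$i$.
\end{lemma}

\begin{proof}
Let $e$, $e'>0$. There is $m\in\NN$ with $-a\leq me$ and
$-a\leq me'$. An interpolant between $\{0,-a\}$ and $\{me,me'\}$ is a
nonzero element of $\idl{e}\cap\idl{e'}$. Hence any two nonzero
elements of~$G^+$ have a nonzero common lower bound in~$G^+$.

Suppose that $G^+\setminus\{0\}$ has a minimal element~$t$. By the
above, $t$ is its least element. Let $m\in\NN$ be least such that
$a+mt\geq0$. Then $a+mt\ngeq t$, so $a=-mt$, which contradicts
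$a\wge0$. Therefore every $e>0$ is a sum of two nonzero elements
of~$G^+$, and so $2e'\leq e$ for some $e'>0$. Apply this repeatedly to
a nonzero common lower bound of the~$e_i$.
\end{proof}

\section{Pure ideals and the weak ordering}\label{S:Weak}

\begin{lemma}\label{L:Below}
Suppose that all ideals of~$G$ are pure. If $0<v\leq na$, with
$n\in\NN$ and $a\in G$, then there is $x$ such that $0<x\leq v$ and
$nx\leq na$.
\end{lemma}

\begin{proof}
Let $m\leq n$ be the largest integer such that $mx\leq na$ for some
$x$ with $0<x\leq v$, and fix such an~$x$. Suppose that $m<n$, and put
$c=na-mx$. By the maximality of~$m$, no $y>0$ lies below both $x$
and~$c$, and no $y>0$ satisfies $2y\leq x$. In particular,
$\idl{x}\cap\idl{c}=0$. As $\idl{x}\oplus\idl{c}$ is pure, it follows
that $mx=ne$ for some $e\in\idl{x}$. Write $x=\sum_jx_j$ and
$e=\sum_jjx_j$ as in Lemma~\ref{L:Layers}. Then
$\idl{x_j}\cap\idl{x-x_j}=0$, so $(m-nj)x_j=0$, for each~$j$. Since
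some $x_j$ is nonzero, $n$ divides~$m$, which contradicts $0<m<n$.
\end{proof}

\begin{proposition}\label{P:WeakInt}
If all ideals of~$G$ are pure, then $\wle$ has interpolation.
\end{proposition}

\begin{proof}
Suppose that $a_1,a_2\wle b_1,b_2$ has no weak interpolant. By Zorn's
Lemma, there is a maximal ideal among those modulo which there is
still none. Purity of ideals passes to quotients, so we may assume
that a weak interpolant exists modulo every nonzero ideal.

Choose $n\in\NN$ and $z\in G$ with $na_i\leq z\leq nb_j$ for all $i$,
$j$, and put $I_{i,j}=\idl{nb_j-na_i}$. Then $z\in nG+I_{i,j}$. For
any ideals $I$ and~$J$, we have
 \[
 (nG+I)\cap(nG+J)=nG+(I\cap J).
 \]
Indeed, if $nc+p=nd+q$ with $p\in I$ and $q\in J$, then the purity of
$I+J$ gives $q-p=ne+nf$ with $e\in I$ and $f\in J$, and
$p+ne=q-nf$ belongs to $I\cap J$. As $z\notin nG$, the intersection
of the four ideals $I_{i,j}$ is therefore nonzero. By four
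applications of Lemma~\ref{L:Below}, we find $x>0$ such that
$n(a_i+x)\leq nb_j$ for all $i$,~$j$.

After a translation, $0$ is a weak interpolant modulo~$\idl{x}$.
Replacing $n$ by a multiple, we get $m\in\NN$ such that
$na_i\leq mx$ and $-mx\leq nb_j$. Hence there is $z'$ such that
 \[
 \{n(a_1+x),\,n(a_2+x),\,-mx\}\leq z'\leq\{nb_1,\,nb_2,\,(m+n)x\}.
 \]
Write $x=\sum_lx_l$ and $z'=\sum_llx_l$ as in Lemma~\ref{L:Layers},
and put $w=\sum_l\lfloor l/n\rfloor x_l$. Then
$na_i\leq z'-nx\leq nw\leq z'\leq nb_j$, a contradiction.
\end{proof}

So the quotient of~$G$ by its torsion subgroup, ordered by~$\wle$, is
an unperforated Riesz group. The factorization lemma of Effros,
Handelman, and Shen (see \cite{EHS80} or
\cite[Proposition~3.15]{POAG}), applied to this quotient, reads as
follows.

\begin{corollary}\label{C:Shen}
Suppose that all ideals of~$G$ are pure. Let $g_i\wge0$ and
$c_i\in\ZZ$ be finite families such that $\sum_ic_ig_i$ is torsion.
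Then there are finite families $h_l\wge0$ and $a_{i,l}\in\ZZ^+$ such
that each $g_i-\sum_la_{i,l}h_l$ is torsion and
$\sum_ic_ia_{i,l}=0$ for each~$l$.
\end{corollary}

\section{Removing gaps}\label{S:Gaps}

We use Dickson's Lemma in the following form. (For a free monoid,
apply the usual statement to each residue class modulo~$n$; in
general, take preimages.)

\begin{lemma}\label{L:Dickson}
Let $M$ be a finitely generated monoid and let $n\in\NN$. Every subset
$D$ of~$M$ has a finite subset $D_0$ such that $D\subseteq D_0+nM$. In
particular, every submonoid of~$M$ containing $nM$ is finitely
generated.
\end{lemma}

\begin{proposition}\label{P:Repair}
Let $J$ be an ideal of~$G$ and let $x\in G^+$. Let $M$ be a monoid
with a finite generating set~$A$, let $D$ be a submonoid of~$M$, and
let $\varphi\colon M\to G$ and
$\lambda_1,\dots,\lambda_r\colon M\to\ZZ$ be homomorphisms. Assume the
following:
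\begin{enumerate}
\item each $a\in A$ satisfies $\varphi(a)\wge0$, and even
$\varphi(a)\wge x$ if some $\lambda_j(a)$ is nonzero;
\item $\varphi(t)\geq0$ modulo $J+\idl{x}$, for all $t\in D$;
\item $\varphi(t)\geq0$ modulo $J$, for all $t\in D$ at which all the
$\lambda_j$ vanish.
\end{enumerate}
Then there are $e_1$, \dots, $e_r\in\idl{x}$, with
$-x\wle2e_j\wle x$, such that
$\varphi(t)+\sum_j\lambda_j(t)e_j\geq0$ modulo~$J$ for all $t\in D$.
\end{proposition}

\begin{proof}
We may assume that $M$ is free on~$A$. Call $a\in A$ \emph{active} if
some $\lambda_j(a)$ is nonzero, and let $|t|$ be the sum of the
coordinates of $t\in M$ at the active generators. A \emph{gap} is an
element $t\in D$ such that $\varphi(t)\ngeq0$ modulo~$J$.

Choose $n\in\NN$ such that $n\varphi(v)\geq n|v|x$ for all $v\in M$.
Choose a finite $D_0\subseteq D$ with $D\subseteq D_0+nM$, and then
$c\in\NN$ with $\varphi(t)+cx\geq0$ modulo~$J$ for all $t\in D_0$. Then
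$\varphi(t+nv)\geq0$ modulo~$J$ whenever $t\in D$ and $|v|\geq c$. It
follows that (2) and~(3) remain true when $D$ is replaced by $D+cnM$.
After this replacement, $cnM$ contains no gap, and $|t|$ is bounded
on the set of gaps.

Let $t$ be a gap with $|t|$ maximal. By~(3), there are $j$ and a sign
$\varepsilon$ with $\varepsilon\lambda_j(t)>0$; in particular,
$|t|>0$. The elements of~$D$ that are not gaps form a submonoid
containing $cnM$, which thus has a finite generating set~$B$. By the
maximality of~$|t|$, the element $s+pt$ is not a gap if $s\in B$,
$\lambda_j(s)\neq0$, and $p\geq0$. Likewise, $pt$ is not a gap if
$p\geq2$. So, by~(2), there is $c'\in\NN$ such that
$-p\varphi(t)\leq c'x$ modulo~$J$ for all $p\geq0$.

Let $N\in\NN$. Lemma~\ref{L:Multi}, applied in $G/J$ to the set
$\{0,-\varphi(t)\}$, gives an element $e$ such that, modulo~$J$,
 \[
 e\geq0,\quad e\geq-\varphi(t),\quad Nc'e\leq c'x,\quad
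 |\lambda_j(s)|\,e\leq\varphi(s)\text{ for all }s\in B.
 \]
By Lemma~\ref{L:Lift}, we may assume that $0\leq e$ and
$Nc'e\leq c'x$ in~$G$. Replace $\varphi$ by
$\varphi+\varepsilon e\lambda_j$. This creates no gap, it removes the
gap~$t$, and it preserves (2) and~(3).

Repeat this operation, with $N=2^{\nu+1}$ at the $\nu$-th step. The
submonoids of non-gaps increase strictly and contain $cnM$, so, by
Lemma~\ref{L:Dickson}, no gap is left after finitely many steps. Let
$e_j$ be the sum of the elements $\varepsilon e$ used
with~$\lambda_j$.
\end{proof}

\section{Abelian categories}\label{S:Cat}

From now until the end of Section~\ref{S:Approx}, $k$ is a countably
infinite field. A \emph{category} is a $k$-linear abelian category
with countably many objects and morphisms. We denote by $\cV$ a
skeleton of the category of finite-dimensional vector spaces. The
Grothendieck group $K_0(\cA)$ is taken with respect to short exact
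sequences, and $[X]$ is the class of an object~$X$.

A \emph{representation} of~$\cA$ is an exact $k$-linear functor
$\rho\colon\cA\to\cV$. It defines a homomorphism
$d_\rho\colon K_0(\cA)\to\ZZ$, $[X]\mapsto\dim\rho X$. We write
$\rho^n$ for the direct sum of $n$ copies of~$\rho$, and $f(z)$ for
$\rho(f)(z)$. A set $\Omega$ of representations is \emph{additive} if
it is closed under finite direct sums. It is \emph{faithful} if no
nonzero object (equivalently, morphism) is annihilated by all its
members.

\begin{lemma}\label{L:Generic}
Let $\Omega$ be additive and faithful, and let $Z$ be an object. Given
finitely many finite-dimensional subspaces
$F_j\subseteq\Hom(Z,Y_j)$, there are $\rho\in\Omega$ and $z\in\rho Z$
such that $f(z)\neq0$ for every nonzero $f$ in any~$F_j$. Dually,
given such subspaces $F_j\subseteq\Hom(Y_j,Z)$, there are
$\rho\in\Omega$ and a linear form $\zeta$ on $\rho Z$ such that
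$\zeta\circ\rho(f)\neq0$ for every nonzero $f$ in any~$F_j$.
\end{lemma}

\begin{proof}
Choose $(\rho,z)$ minimizing the sum of the dimensions of the spaces
$\{f\in F_j\mid f(z)=0\}$. If one of them contains some $f\neq0$, pick
$(\rho',z')$ with $f(z')\neq0$; then $(\rho\oplus\rho',(z,z'))$ gives
a smaller sum. The dual statement is proved in the same way.
\end{proof}

\begin{lemma}\label{L:Sandwich}
Let $P_1$, \dots, $P_n$ be subspaces of equal dimension in a
finite-dimensional space~$W$. Let $\Gamma_0\subseteq\Gamma_1$ be
subspaces with $\Gamma_0\cap P_i=0$ and $\Gamma_1+P_i=W$ for all~$i$.
Then the $P_i$ have a common complement between $\Gamma_0$
and~$\Gamma_1$.
\end{lemma}

\begin{proof}
The images of the spaces $P_i\cap\Gamma_1$ in $\Gamma_1/\Gamma_0$ have
equal dimensions. As $k$ is infinite, they have a common complement.
Take its preimage.\end{proof}

For an object $E$ and a finite-dimensional space~$V$, the object
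$E\otimes V$ is a sum of $\dim V$ copies of~$E$, functorial in~$V$. We
identify $\rho(E\otimes V)$ with $\rho E\otimes V$. The
\emph{components} of $y\in\rho E\otimes V$ are the vectors
$(1\otimes\lambda)(y)$, for $\lambda\in V^*$. They form a subspace
$\Gamma_0$ of $\rho E$, and
 \begin{equation}\label{Eq:Comp}
 \Gamma_0\otimes V'=\{(1\otimes f)(y)\mid f\in\Hom(V,V')\}
 \end{equation}
for every finite-dimensional space~$V'$.

\section{Adjoining a common complement}\label{S:Adjoin}

In Sections~\ref{S:Adjoin}--\ref{S:Indep}, we fix a category~$\cA$ and
two subobjects $B_1$, $B_2$ of an object~$E$, possibly equal. Put
$\beta=[B_1]-[B_2]$, and call a representation $\rho$ \emph{balanced}
if $d_\rho(\beta)=0$. We also fix an additive set $\Omega$ of balanced
representations. Until Theorem~\ref{T:Adjoin}, we assume that
$\Omega$ is faithful.

A \emph{model} is a pair $\mu=(\rho,\Gamma)$, where $\rho\in\Omega$
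and $\Gamma$ is a common complement of $\rho B_1$ and $\rho B_2$
in~$\rho E$. A \emph{pencil} is a triple $\pa=(Z,V,q)$, where $V$ is a
finite-dimensional space and $q\colon Z\to E\otimes V$ is a morphism
of~$\cA$. For a subspace $W$ of~$V$ and a model~$\mu$, we put
 \[
 Z_W=q^{-1}(E\otimes W),\qquad
 K(\pa)_\mu=\{z\in\rho Z\mid q(z)\in\Gamma\otimes V\}.
 \]
For a morphism $p\colon Z\to X$, we denote by $\pa_p$ the restriction
of~$\pa$ to $\ker p$. A \emph{definable subspace} of~$X$ is a family,
indexed by the models, of the form $pK(\pa)=(p(K(\pa)_\mu))_\mu$.

Definable subspaces are closed under direct sums, under images by
morphisms of~$\cA$, and (by taking pullbacks) under preimages. Hence
they are closed under finite sums and intersections. We define a
category $\cA_\Omega$ as follows. Its objects are the families of
quotients $D/D'$, where $D'\subseteq D$ are definable subspaces of some
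object. A morphism $D/D'\to D_1/D'_1$ is a family of linear maps whose
graphs, pulled back to $D\oplus D_1$, form a definable subspace. The
closure properties show that linear combinations, composites, and
inverses of morphisms are morphisms, and that kernels and images of
morphisms are definable. So $\cA_\Omega$ is an abelian category, and
the subobjects of $D/D'$ are the $D''/D'$ with $D''$ definable.

Taking $V=0$, we get an exact functor $\iota\colon\cA\to\cA_\Omega$.
Evaluation at a model $(\rho,\Gamma)$ is a representation of
$\cA_\Omega$ that extends~$\rho$. The pencil $(E,k,\mathrm{id})$
defines a common complement of $\iota B_1$ and $\iota B_2$
in~$\iota E$.

A pencil $\pa=(Z,V,q)$ can be simplified in two situations.
\begin{itemize}
\item[(L)] Suppose that $(1\otimes\lambda)q(Z)\subseteq B_i$, for some
$i$ and some nonzero $\lambda\in V^*$. Put $V^\circ=\ker\lambda$ and
$\pa^\circ=(Z_{V^\circ},V^\circ,q)$. As $\Gamma\cap\rho B_i=0$ in
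every model, $K(\pa)=K(\pa^\circ)$.
\item[(R)] Suppose that $B_i\otimes v\subseteq q(Z)$, for some $i$ and
some nonzero $v\in V$. Let $\pa/v$ be the induced pencil
$Z\to E\otimes(V/kv)$. As $\Gamma\oplus\rho B_i=\rho E$ in every
model, $K(\pa)\subseteq K(\pa/v)$, and the quotient is isomorphic
to~$\iota B_i$. If moreover $B_i\otimes v\subseteq q(\ker p)$, for some
$p\colon Z\to X$, then $pK(\pa)=pK(\pa/v)$.
\end{itemize}
We say that $\pa$ is \emph{left reduced} if (L) does not apply,
\emph{right reduced} if (R) does not apply, and \emph{reduced} if
neither applies.

\section{Weighted posets}\label{S:Weights}

Put $Q=K_0(\cA)/\ZZ\beta$, and take the classes of objects as a
positive cone. This is a partial ordering, because $\Omega$ is
faithful and its members are balanced. Let $b\in Q$ be the common
class of $B_1$ and~$B_2$.

A \emph{weighted poset} is a pair $(L,\chi)$, where $L$ is a countable
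poset with a least element and with no infinite ascending chain, and
$\chi\colon L\to Q$ is any map. We add weighted posets by taking
direct products and adding the weights. We put
$(L,\chi)\sqsubseteq(L',\chi')$ if there is an isotone map
$\Phi\colon L\to L'$ such that $\chi\leq\chi'\circ\Phi$. This makes the
isomorphism classes of weighted posets into a preordered monoid. We
preorder its group of differences by letting $x'-x\geq0$ whenever
$x+y\sqsubseteq x'+y$ for some~$y$, and we denote by $\widehat{Q}$ the
associated partially ordered group. One-element posets give a
homomorphism $Q\to\widehat{Q}$.

\begin{lemma}\label{L:Tarski}
The map $Q\to\widehat{Q}$ is an order-embedding.
\end{lemma}

\begin{proof}
It is clearly isotone. If $g\in Q$ becomes positive in~$\widehat{Q}$,
then there are a weighted poset $(L,\chi)$ and an isotone map
$\Phi\colon L\to L$ such that $\chi(x)\leq\chi(\Phi(x))+g$ for
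all~$x$. The iterates of~$\Phi$ at the least element of~$L$ ascend,
so they reach a fixed point. Evaluating there, we get $g\geq0$.
\end{proof}

For a pencil $\pa=(Z,V,q)$, let $r(\pa)\in\widehat{Q}$ be the class of
the subspace lattice $\Sub V$ with the weights
 \[
 \chi_{\pa}(W)=[Z_W]-(\dim W)b.
 \]

\begin{lemma}\label{L:Moves}
We have $r(\pa)=r(\pa^\circ)$ in situation \textup{(L)}, and
$r(\pa)=r(\pa/v)-b$ in situation \textup{(R)}.
\end{lemma}

\begin{proof}
In (L), the weights of $\pa^\circ$ are those of~$\pa$ on
$\Sub V^\circ$. If $W\nsubseteq V^\circ$, then
$Z_W/Z_{W\cap V^\circ}$ embeds into~$B_i$. So the isotone retraction
$W\mapsto W\cap V^\circ$ does not decrease the weights.

In (R), $\chi_{\pa}(W)=\chi_{\pa/v}(W/kv)-b$ whenever $v\in W$. If
$v\notin W$, then $B_i$ embeds into $Z_{W+kv}/Z_W$. So the isotone
retraction $W\mapsto W+kv$ does not decrease the weights.
\end{proof}

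\begin{lemma}\label{L:Monotone}
Let $\pa=(Z,V,q)$ and $\pa'=(Z',V',q')$ be pencils, and let
$p\colon Z\to X$ and $p'\colon Z'\to X$. If
$pK(\pa)\subseteq p'K(\pa')$, then
$r(\pa)-r(\pa_p)\leq r(\pa')-r(\pa'_{p'})$.
\end{lemma}

\begin{proof}
If (L) applies to~$\pa$, then it applies to $\pa_p$ with the
same~$\lambda$. If (R) applies to $\pa'_{p'}$, then it applies
to~$\pa'$ with the same~$v$. These simplifications change neither the
assumption nor, by Lemma~\ref{L:Moves}, the conclusion. So we may
assume that $\pa$ is left reduced and $\pa'_{p'}$ is right reduced.

Let $c\colon X\oplus(E\otimes V')\to C$ be the cokernel of $(p',q')$.
We claim that
 \begin{equation}\label{Eq:Factor}
 c\circ\bigl(p,(1\otimes f)q\bigr)=0,
 \quad\text{for some linear }f\colon V\to V'.
 \end{equation}
Suppose otherwise. By Lemma~\ref{L:Generic}, there are
$\rho_0\in\Omega$ and $z\in\rho_0Z$ at which none of these morphisms
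vanishes, and neither does any of the morphisms $Z\to E/B_i$ induced by
a nonzero $\lambda\in V^*$. Let $\Gamma_0$ be the space of components
of $q(z)$. Then $\Gamma_0\cap\rho_0B_i=0$. By \eqref{Eq:Comp}, there is
a linear form $\zeta_0$ on $\rho_0C$ that vanishes on
$c(0\oplus(\Gamma_0\otimes V'))$ but not at $c(p(z),0)$.

As $\pa'_{p'}$ is right reduced, $c$ is nonzero on
$0\oplus(B_i\otimes v)$ for each $v\neq0$. So Lemma~\ref{L:Generic}
gives $\rho_1\in\Omega$ and a form $\zeta_1$ on $\rho_1C$ that is
nonzero on each $c(0\oplus(\rho_1B_i\otimes v))$. Put
$\rho=\rho_0\oplus\rho_1$, $\zeta=(\zeta_0,\zeta_1)$, and let
$\Gamma_1$ be the kernel of the map
 \[
 \rho E\to(V')^*,\qquad
 x\mapsto\bigl(v\mapsto\zeta c(0,x\otimes v)\bigr).
 \]
This map vanishes on~$\Gamma_0$, and its restriction to each
$\rho B_i$ is surjective. By Lemma~\ref{L:Sandwich}, there is a model
$(\rho,\Gamma)$ with $\Gamma_0\subseteq\Gamma\subseteq\Gamma_1$. In
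this model $z$ belongs to $K(\pa)$, so $p(z)=p'(z')$ for some $z'$ with
$q'(z')\in\Gamma\otimes V'$. Hence
$\zeta c(p(z),0)=\zeta c(p'(z'),q'(z'))=0$, a contradiction. This
proves \eqref{Eq:Factor}.

Now replace $Z$ by the pullback of $(p,(1\otimes f)q)$ and $(p',q')$,
which maps onto~$Z$. This adds the same constant to $r(\pa)$ and to
$r(\pa_p)$. So we may assume that there is $g\colon Z\to Z'$ with
$p=p'g$ and $(1\otimes f)q=q'g$. For $W\in\Sub V$ and $W'\in\Sub V'$,
we have an exact sequence
 \[
 0\to Z_{W\cap f^{-1}W'}\cap\ker p\to
 Z_W\oplus(Z'_{W'}\cap\ker p')\xrightarrow{(g,1)}Z'_{fW+W'},
 \]
while $\dim W+\dim W'=\dim(fW+W')+\dim(W\cap f^{-1}W')$. Therefore the
isotone map $(W,W')\mapsto(fW+W',\,W\cap f^{-1}W')$ witnesses that
$r(\pa)+r(\pa'_{p'})\leq r(\pa')+r(\pa_p)$.
\end{proof}

\begin{proposition}\label{P:Embed}
The functor $\iota$ induces an embedding of $Q$ into
$K_0(\cA_\Omega)$. If the class of an object of $\cA_\Omega$ lies in
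the image, then it is equal to $[\iota X]$ for some object~$X$
of~$\cA$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:Monotone}, the rule $\Delta(pK(\pa))=r(\pa)-r(\pa_p)$
defines an isotone function on the definable subspaces of each object.
For $D=pK(\pa)$ and $f\colon X\to Y$, we have $fD=fpK(\pa)$ and
$D\cap\ker f=pK(\pa_{fp})$, whence
 \[
 \Delta(D)=\Delta(fD)+\Delta(D\cap\ker f).
 \]
Put $\Delta(D/D')=\Delta(D)-\Delta(D')\in\widehat{Q}^+$. If $\Theta$ is
the graph of an isomorphism $D/D'\to D_1/D'_1$, then the two
projections give
$\Delta(D)+\Delta(D'_1)=\Delta(\Theta)=\Delta(D_1)+\Delta(D')$. So
$\Delta$ is invariant under isomorphism. It is then additive on short
exact sequences, and it defines a homomorphism
$K_0(\cA_\Omega)\to\widehat{Q}$. Since $\iota B_1\cong\iota B_2$, the
functor $\iota$ induces a map $Q\to K_0(\cA_\Omega)$. The composite of
these two maps is the order-embedding of Lemma~\ref{L:Tarski}, and
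both statements follow.
\end{proof}

\section{Independence of reduced pencils}\label{S:Indep}

A pencil is \emph{embedded} if $q$ is the inclusion of a subobject. A
\emph{morphism} $(Z,V)\to(Z',V')$ of embedded pencils is a linear map
$f\colon V\to V'$ such that $(1\otimes f)(Z)\subseteq Z'$. This defines
an additive category with split idempotents, whose spaces of morphisms
are finite-dimensional. Hence the Krull--Schmidt Theorem holds. We put
$h(\pa,\pb)=\dim\Hom(\pa,\pb)$. Left reduced and right reduced
embedded pencils are each closed under direct sums and direct
summands.

\begin{lemma}\label{L:Test}
Let $\pa$, $\pa'$, $\pb$ be embedded pencils, with $\pa$ and $\pa'$
right reduced and $\pb$ left reduced. Then there are models
$\mu=(\rho,\Gamma)$ and $\tilde\mu=(\rho,\tilde\Gamma)$, with the
same~$\rho$, such that
 \[
 \dim K(\pc)_\mu-\dim K(\pc)_{\tilde\mu}=h(\pb,\pc),
 \quad\text{for }\pc\in\{\pa,\pa'\}.
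 \]
\end{lemma}

\begin{proof}
Write $\pb=(Y,W)$; we may assume that $W\neq0$. Then $B_i\neq E$, so
$\tilde\pb=(E\otimes W,W)$ is left reduced. Moreover,
$h(\tilde\pb,\pc)=0$ whenever $\pc$ is right reduced. We apply
Lemma~\ref{L:Generic} to $Y$ and to $E\otimes W$, and we take the
direct sum $\rho_0$ of the two resulting representations. By
\eqref{Eq:Comp}, the two vectors can be chosen so that their spaces of
components $\Gamma_0$ and $\tilde\Gamma_0$ have dimension $\dim W$,
meet each $\rho_0B_i$ in zero, and satisfy
 \begin{equation}\label{Eq:Count}
 \dim\bigl(\rho_0Z_{\pc}\cap(\Gamma_0\otimes V_{\pc})\bigr)=h(\pb,\pc),
 \qquad\rho_0Z_{\pc}\cap(\tilde\Gamma_0\otimes V_{\pc})=0,
 \end{equation}
for $\pc=(Z_{\pc},V_{\pc})\in\{\pa,\pa'\}$.

Put $(Z,V)=\pa\oplus\pa'$. Let $\zeta_1$, \dots, $\zeta_s$ be linear
forms on $\rho_0E\otimes V$ with common kernel $\rho_0Z$. As $(Z,V)$ is
right reduced, there are $\rho_1\in\Omega$ and a form $\zeta$ on
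$\rho_1E\otimes V$ that vanishes on $\rho_1Z$, but on no
$\rho_1B_i\otimes v$ with $v\neq0$. Put $\rho=\rho_0\oplus\rho_1^s$.
Extend $\zeta_j$ to a form $\eta_j$ on $\rho E\otimes V$, by using
$\zeta$ on the $j$-th copy of~$\rho_1$ and zero on the others. The map
 \[
 \rho E\to(V^*)^s,\qquad
 x\mapsto\bigl(v\mapsto\eta_j(x\otimes v)\bigr)_j,
 \]
is surjective on each $\rho B_i$. By Lemma~\ref{L:Sandwich}, its kernel
contains a common complement~$U$ of the four spaces
$\rho B_i\oplus\Gamma_0$ and $\rho B_i\oplus\tilde\Gamma_0$. Put
$\Gamma=U\oplus\Gamma_0$ and $\tilde\Gamma=U\oplus\tilde\Gamma_0$.

Let $x\in U\otimes V$ and $y\in\rho_0E\otimes V$, with
$x+y\in\rho Z$. Then $\zeta_j(y)=\eta_j(x+y)=0$ for all~$j$, so $y$
and~$x$ both belong to $\rho Z$. Therefore,
 \[
 K(\pc)_\mu=\bigl(\rho Z_{\pc}\cap(U\otimes V_{\pc})\bigr)\oplus
 \bigl(\rho_0Z_{\pc}\cap(\Gamma_0\otimes V_{\pc})\bigr),
 \]
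and similarly for~$\tilde\mu$. We conclude by \eqref{Eq:Count}.
\end{proof}

An element of $K_0(\cA_\Omega)$ is \emph{steady} if its dimension in a
model $(\rho,\Gamma)$ depends only on~$\rho$.

\begin{proposition}\label{P:Steady}
The steady elements are exactly those in the image of $K_0(\cA)$, and
the quotient of $K_0(\cA_\Omega)$ by this image is free.
\end{proposition}

\begin{proof}
Since $[pK(\pa)]=[K(\pa)]-[K(\pa_p)]$, the elements $[K(\pa)]$ generate
$K_0(\cA_\Omega)$. Replacing $Z$ by $q(Z)$, or applying (L) or~(R),
changes $[K(\pa)]$ by an element of the image of $K_0(\cA)$. So the
quotient is generated by the $[K(\pa)]$, with $\pa$ ranging over the
isomorphism classes of indecomposable reduced embedded pencils. The
elements of the image are steady. Hence it suffices to prove that no
nontrivial integer combination of those generators is steady.

Suppose otherwise. Then there are reduced embedded pencils $\pa\neq0$
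and~$\pa'$, with no common indecomposable summand, such that
$[K(\pa)]-[K(\pa')]$ is steady. By Lemma~\ref{L:Test},
 \begin{equation}\label{Eq:Aus}
 h(\pb,\pa)=h(\pb,\pa'),\quad
 \text{for every left reduced embedded pencil }\pb.
 \end{equation}
A basis of $\Hom(\pa,\pa')$ defines a morphism
$f\colon\pa\to(\pa')^n$. Let $\pb$ be its cokernel; that is, $\pb$
consists of the cokernel of the linear map~$f$, together with the
image of the subobject of $(\pa')^n$. Then $\pb$ is left reduced. For
each~$\pc$, the sequence
 \[
 0\to\Hom(\pb,\pc)\to\Hom((\pa')^n,\pc)\to\Hom(\pa,\pc)
 \]
is exact. Its last map is surjective for $\pc=\pa'$, and thus, by
\eqref{Eq:Aus}, also for $\pc=\pa$. So the identity of~$\pa$ factors
through~$f$, and $\pa$ is a direct summand of $(\pa')^n$. This
contradicts the Krull--Schmidt Theorem.
\end{proof}

Now we drop the assumption that $\Omega$ be faithful. The objects
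annihilated by~$\Omega$ form a Serre subcategory~$\cN$, and we put
$\cA_\Omega=(\cA/\cN)_\Omega$. Recall that $K_0(\cA/\cN)$ is the
quotient of $K_0(\cA)$ by the classes of the objects of~$\cN$. Thus
Propositions~\ref{P:Embed} and~\ref{P:Steady} yield the following.

\begin{theorem}\label{T:Adjoin}
Let $\Omega$ be an additive set of balanced representations of~$\cA$.
The exact functor $\iota\colon\cA\to\cA_\Omega$ has the following
properties:
\begin{enumerate}
\item $\iota B_1$ and $\iota B_2$ have a common complement in
$\iota E$;
\item the kernel of $K_0(\iota)$ is generated by $\beta$ and the
classes of the objects annihilated by~$\Omega$, and its cokernel is
free;
\item if $F$ is an object of $\cA_\Omega$ and $[F]$ is steady, then
$[F]=[\iota X]$ for some object $X$ of~$\cA$.
\end{enumerate}
\end{theorem}

For an additive subset $\Omega'$ of~$\Omega$, restriction of families
defines an exact functor $\cA_\Omega\to\cA_{\Omega'}$. It commutes
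with~$\iota$ and with evaluation at the models over~$\Omega'$.

\section{Approximations}\label{S:Approx}

In this section $G$ is a Riesz group with order-unit~$u$.

Let $H$ be a subgroup of $K_0(\cA)$. We write $\sigma\equiv_H\rho$ if
$d_\sigma$ and $d_\rho$ agree on~$H$. An object~$X$ is \emph{$H$-rigid
at~$\rho$} if
 \[
 \sigma\equiv_H\rho^n\ \Longrightarrow\ d_\sigma[X]=nd_\rho[X],
 \]
for every representation $\sigma$ and every $n\in\NN$. This holds if
$[X]\in H$, and it is preserved by direct sums of objects. We shall
often use the fact that \emph{rigidity at~$\rho$ implies rigidity at
every direct summand of a power of~$\rho$}. Indeed, if
$\rho^m\cong\tau\oplus\tau'$ and $\sigma\equiv_H\tau^n$, then
$\sigma\oplus(\tau')^n\equiv_H\rho^{mn}$.

\begin{definition}\label{D:Approx}
Let $\cA$ be a category, let $H$ be a finitely generated subgroup of
$K_0(\cA)$, and let $\varphi\colon K_0(\cA)\to G$ be a group
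homomorphism with $u\in\varphi(H)$. The triple $(\cA,H,\varphi)$ is an
\emph{approximation} if there is a finite family of representations
$\rho_i$, with \emph{multiplicities} $g_i\wge0$ in~$G$
($i\in\Lambda$), such that the following hold.
\begin{itemize}
\item[(A1)] The homomorphism $\psi=\varphi-\sum_ig_id_{\rho_i}$ has
finite range.
\item[(A2)] Let $J$ be an ideal of~$G$, and say that $\rho_i$ is
\emph{alive} at~$J$ if $\idl{g_i}\nsubseteq J$. If an object~$X$ is
$H$-rigid at the direct sum of the $\rho_i$ alive at~$J$, then
$\varphi[X]\geq0$ modulo~$J$.
\end{itemize}
\end{definition}

In particular, $\varphi[X]\geq0$ whenever $[X]\in H$. For
$S\subseteq\Lambda$, we put
 \[
 \rho_S=\bigoplus_{i\in S}\rho_i,\qquad
 J_S=\sum_{i\notin S}\idl{g_i}.
 \]
Then $J_\Lambda=0$. By (A1), $J_\varnothing$ contains a positive
multiple of~$u$, so $J_\varnothing=G$. Condition (A2) is equivalent to
the following, for all $S\subseteq\Lambda$:
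 \begin{equation}\label{Eq:A2}
 \text{if }X\text{ is }H\text{-rigid at }\rho_S,\text{ then }
 \varphi[X]\geq0\text{ modulo }J_S.
 \end{equation}
An \emph{extension} of $(\cA,H,\varphi)$ is an approximation
$(\cA',H',\varphi')$, together with an exact $k$-linear functor
$\cA\to\cA'$, whose induced map on $K_0$ sends $H$ into~$H'$ and
carries $\varphi$ to~$\varphi'$ \emph{on~$H$}. The values of~$\varphi$
outside~$H$ are allowed to change.

\begin{lemma}\label{L:Value}
Let $g\in G^+$. Every approximation has an extension
$(\cA',H',\varphi')$ in which some object $X$ satisfies $[X]\in H'$ and
$\varphi'[X]=g$.
\end{lemma}

\begin{proof}
Take $\cA'=\cA\times\cV$, $H'=H\times\ZZ$, and
$\varphi'(t,n)=\varphi(t)+ng$. Add the second projection to the family
of representations, with multiplicity~$g$. If $(X,V)$ satisfies the
assumption of (A2) at an ideal, then so does~$X$.
\end{proof}

\begin{lemma}\label{L:Enlarge}
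Let $(\cA,H,\varphi)$ be an approximation, and let $H'\supseteq H$ be a
finitely generated subgroup of $K_0(\cA)$. Then there is an
approximation $(\cA,H',\varphi')$ such that $\varphi'$ agrees with
$\varphi$ on~$H$.
\end{lemma}

\begin{proof}
Let $S\subseteq\Lambda$ be nonempty. The restrictions to~$H'$ of the
maps $d_\sigma-md_{\rho_S}$, where $m\in\NN$ and
$\sigma\equiv_H\rho_S^m$, span a finite-dimensional space over~$\QQ$.
By passing to powers, we find one $n\in\NN$ and, for each~$S$, a finite
family $\Sigma_S$ of representations $\sigma\equiv_H\rho_S^n$, such
that this space is spanned by the restrictions of the maps
 \[
 \lambda_\sigma=d_\sigma-nd_{\rho_S},\qquad\sigma\in\Sigma_S.
 \]
By enlarging the families, in the order of increasing~$|S|$, we may
assume that $\sigma\oplus\rho_{S\setminus T}^n$ belongs to $\Sigma_S$
whenever $T\subseteq S$ and $\sigma\in\Sigma_T$. We regard the families
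as disjoint, and we let $r$ be their total size. Put $N=3nr+2$, and let
$\tau_S$ be the direct sum of $\rho_S$ and all members of~$\Sigma_S$.

\begin{claim}\label{Cl:Rigid}
If $X$ is $H'$-rigid at $\tau_S$ and $\lambda_\sigma[X]=0$ for all
$\sigma\in\Sigma_S$, then $X$ is $H$-rigid at~$\rho_S$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $\pi\equiv_H\rho_S^m$. There are $l\in\NN$ and integers $c_\sigma$
such that the map
$\gamma=l(d_\pi-md_{\rho_S})-\sum_\sigma c_\sigma\lambda_\sigma$
vanishes on~$H'$. For large $c\in\NN$, the map $\gamma+cd_{\tau_S}$ is a
combination of $d_\pi$, $d_{\rho_S}$, and the $d_\sigma$ with
coefficients in~$\NN$. So it is equal to $d_{\pi'}$ for some
$\pi'\equiv_{H'}\tau_S^c$. Hence $\gamma[X]=0$, and thus
$d_\pi[X]=md_{\rho_S}[X]$.
\end{proof}

We shall choose multiplicities $y_\sigma$ for the new representations.
Given these, we put
 \[
 \varphi'=\varphi+\sum_\sigma y_\sigma\lambda_\sigma,\qquad
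 g'_i=g_i-n\sum_{S\ni i}\sum_{\sigma\in\Sigma_S}y_\sigma,
 \]
and we give $\rho_i$ the new multiplicity~$g'_i$. Then $\varphi'$ agrees
with $\varphi$ on~$H$, and (A1) holds with the same~$\psi$. For each
nonempty~$S$ there will be $x_S\in G^+$ such that
 \begin{equation}\label{Eq:Size}
 Nx_S\wle g_i,\quad y_\sigma\in\idl{x_S},\quad
 x_S\wle2y_\sigma\wle3x_S\qquad(i\in S,\ \sigma\in\Sigma_S).
 \end{equation}
These conditions imply that $g_i\wle2g'_i\wle2g_i$, that
$x_S\wle g'_i$ for $i\in S$, and that $x_S\in J_T$ unless
$S\subseteq T$.

We start with all $x_S$ and $y_\sigma$ equal to zero. Call an ideal~$J$
\emph{good} if (A2) holds at~$J$ for $H'$, the current~$\varphi'$, and
the current multiplicities. This property is not affected when the
$y_\sigma$ are changed by elements of~$J$. We treat the sets~$S$ in the
order of increasing size, changing only $x_S$ and the $y_\sigma$ with
$\sigma\in\Sigma_S$, so as to make all ideals containing $J_S$ good.
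For $S=\varnothing$ there is nothing to do. The work done for an
earlier set~$T$ is never undone, because $x_S\in J_T$. As
$J_\Lambda=0$, the last step completes the proof.

So let $S$ be the next set, and let $I$ be the ideal generated by
 \[
 A=\{a\in G^+\mid 2Na\wle g_i\text{ for all }i\in S\}.
 \]

\begin{claim}\label{Cl:Good}
Every ideal containing $J_S+I$ is good.
\end{claim}

\begin{proof}[Proof of Claim]
Suppose that an object~$X$ violates (A2) at such an ideal. Enlarge that
ideal to an ideal~$P$, maximal such that $\varphi'[X]\ngeq0$ modulo~$P$.
Then $X$ violates (A2) at~$P$. So $P$ contains no $J_T$ with
$T\subsetneq S$, and thus $\idl{g_i}\nsubseteq P$ for all $i\in S$.
Choose $m\in\NN$ such that all $mg_i$ are positive. As
$\varphi'[X]\wge0$ by (A1), Lemma~\ref{L:Critical} applies in $G/P$. It
gives $a>0$ in $G/P$ with $2Nma\leq mg_i$ for all $i\in S$. By
Lemma~\ref{L:Lift}, $a$ lifts to an element of~$A$, which contradicts
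$A\subseteq P$.
\end{proof}

Let $L$ be the index set of the enlarged family of representations, and
put $M=(\ZZ^+)^L\times\im\psi$. To an object~$X$ we associate its
\emph{type} in~$M$, which consists of its dimensions in those
representations and of $\psi[X]$. Both $\varphi'[X]$ and
$\lambda_\sigma[X]$ are computed from the type, by homomorphisms
on~$M$ that we denote by the same letters.

For $F\subseteq L$, let $I_F$ be the sum of $J_S$ and the ideals
generated by the multiplicities with index outside~$F$. Let $D_F$ be the
set of types of the objects that are $H'$-rigid at the sum of the
representations indexed by~$F$. By Claim~\ref{Cl:Good},
$\varphi'\geq0$ modulo $I_F+I$ on~$D_F$. As $\varphi'\geq0$ on $mM$ for
some $m\in\NN$, Lemma~\ref{L:Dickson} shows that finitely many elements
of~$A$ suffice here in place of~$I$, for all~$F$. By
Lemma~\ref{L:Upper}, they have an upper bound $x\in G^+$ such that
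$Nx\wle g_i$ for all $i\in S$. Then
 \begin{equation}\label{Eq:GoodX}
 \text{every ideal }J\supseteq J_S+\idl{x}\text{ is good},
 \end{equation}
as we see by letting $F$ index the representations alive at~$J$.

Now put $x_S=x$, and $y_\sigma=x$ for all $\sigma\in\Sigma_S$. This
preserves \eqref{Eq:GoodX}. Let $D$ be the monoid of types of the
objects that are $H'$-rigid at~$\tau_S$. We verify the assumptions of
Proposition~\ref{P:Repair} for $J_S$, $x$, $\varphi'$, and the
$\lambda_\sigma$ with $\sigma\in\Sigma_S$.

We generate $M$ by the unit vectors and the elements of $\im\psi$. The
$\lambda_\sigma$ vanish at all these generators, except at those
indexed by $S$ or~$\Sigma_S$, where $\varphi'$ takes values $\wge x$.
This gives~(1). Each representation alive at $J_S+\idl{x}$ is a direct
summand of~$\tau_S$, so \eqref{Eq:GoodX} gives~(2). For~(3), let $X$ be
as in Claim~\ref{Cl:Rigid}. Then $X$ is $H$-rigid at~$\rho_S$, so
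$\varphi[X]\geq0$ modulo~$J_S$ by \eqref{Eq:A2}. For
$\sigma\in\Sigma_T$, we have $\lambda_\sigma[X]=0$ if $T\subseteq S$,
and $y_\sigma\in J_S$ otherwise. Hence $\varphi'[X]$ is congruent to
$\varphi[X]$ modulo~$J_S$, which gives~(3).

Add to the $y_\sigma$, for $\sigma\in\Sigma_S$, the elements provided by
Proposition~\ref{P:Repair}. This preserves \eqref{Eq:Size} and
\eqref{Eq:GoodX}, and now $\varphi'\geq0$ modulo $J_S$ on~$D$. Let
$J\supseteq J_S$. If $x\in J$, then $J$ is good by \eqref{Eq:GoodX}. If
$x\notin J$, then all $\rho_i$ with $i\in S$ and all members
of~$\Sigma_S$ are alive at~$J$. So the objects concerned by (A2) have
their types in~$D$, and $J$ is good again.
\end{proof}

\begin{lemma}\label{L:Complement}
Suppose that all ideals of~$G$ are pure. Let $(\cA,H,\varphi)$ be an
approximation, and let $B_1$, $B_2$ be subobjects of an object~$E$ such
that $\beta=[B_1]-[B_2]$ lies in~$H$ and $\varphi(\beta)=0$. Then
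$(\cA,H,\varphi)$ has an extension in which $B_1$ and $B_2$ have a
common complement in~$E$.
\end{lemma}

\begin{proof}
By (A1), $\sum_id_{\rho_i}(\beta)g_i$ is torsion. Let $h_l$ and
$a_{i,l}$ be given by Corollary~\ref{C:Shen}. Since $\idl{h_l}$ is
pure, we can arrange that $h_l\in\idl{h_l}$ by adding a torsion element
to~$h_l$. The representations $\bigoplus_i\rho_i^{a_{i,l}}$, with
multiplicities~$h_l$, are balanced and satisfy (A1). They satisfy (A2)
as well, since each $\rho_i$ alive at an ideal is a summand of a new
representation alive at that ideal. So we may assume that
\emph{each $\rho_i$ is balanced and $g_i\in\idl{g_i}$}.

For $S\subseteq\Lambda$, let $\Omega_S$ be the set of all balanced
representations~$\sigma$ such that
$\sigma\oplus\sigma'\equiv_H\rho_S^n$ for some $\sigma'$ and~$n$. As
$\beta\in H$, such a $\sigma'$ also belongs to~$\Omega_S$. The set
$\Omega_S$ is additive, it contains $\rho_i$ for $i\in S$, and it
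increases with~$S$. Put $K_S=K_0(\cA_{\Omega_S})$, and let
$\iota_S\colon K_0(\cA)\to K_S$ be the canonical map.

We construct homomorphisms $\psi_S\colon K_S\to G/J_S$ with finite
range, which are compatible with the restriction maps $K_S\to K_T$ for
$T\subseteq S$, and such that $\psi_S\iota_S$ is the reduction
of~$\psi$. First, $\psi(\beta)=0$. Next, an object~$X$ annihilated by
$\Omega_S$ is $H$-rigid at~$\rho_S$. So, in $G/J_S$, the element
$\psi[X]=\varphi[X]$ is both positive and torsion, thus zero. By
Theorem~\ref{T:Adjoin}(2), $\psi_S$ is therefore well defined on the
image of~$\iota_S$, and this image has a free complement in~$K_S$.

Put $\psi_\varnothing=0$, let $S\neq\varnothing$, and suppose that
$\psi_T$ has been constructed for all $T\subsetneq S$. Let $t$ belong
to a basis of that complement. The values $\psi_{S\setminus\{i\}}(t)$,
for $i\in S$, are pairwise compatible, as $J_T+J_{T'}=J_{T\cap T'}$. So
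they have a common lift $v\in G$. A positive multiple of~$v$ lies in
the pure ideal $\bigcap_{i\in S}J_{S\setminus\{i\}}$, so $v$ can be
chosen torsion. Only finitely many families of values occur, so
finitely many such~$v$ suffice for all~$t$. We let $\psi_S(t)$ be the
class of~$v$. This completes the construction.

Now put $\cA'=\cA_{\Omega_\Lambda}$ and $H'=\iota_\Lambda(H)$. Choose a
model $\rho'_i=(\rho_i,\Gamma_i)$ for each~$i$, view it as a
representation of~$\cA'$ with multiplicity~$g_i$, and put
 \[
 \varphi'=\psi_\Lambda+\sum_ig_id_{\rho'_i}.
 \]
Then (A1) holds and $\varphi'\iota_\Lambda=\varphi$. It remains to
verify \eqref{Eq:A2}.

Let $F$ be an object of~$\cA'$ that is $H'$-rigid at~$\rho'_S$, and put
$d=d_{\rho'_S}[F]$. If $\sigma\equiv_H\rho_S^n$, then $F$ has dimension
$nd$ in every model $(\sigma,\Gamma)$. Since dimension is additive with
respect to direct sums of models, the image of $[F]$ in~$K_S$ is
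steady. By Theorem~\ref{T:Adjoin}(3), this image is $\iota_S[X]$ for
some object~$X$ of~$\cA$. So $d_\sigma[X]=nd$ whenever
$\sigma\equiv_H\rho_S^n$, that is, $X$ is $H$-rigid at~$\rho_S$. Hence
$\varphi[X]\geq0$ modulo~$J_S$. Finally, the reduction of $\varphi'$
modulo~$J_S$ is $\psi_S+\sum_{i\in S}g_id_{\rho'_i}$, which factors
through~$K_S$. So $\varphi'[F]$ is congruent to $\varphi[X]$
modulo~$J_S$.
\end{proof}

\section{The realization theorem}\label{S:Main}

By iterating Lemmas~\ref{L:Value}, \ref{L:Enlarge},
and~\ref{L:Complement}, we obtain our main result.

\begin{theorem}\label{T:Main}
Let $G$ be a countable Riesz group with order-unit~$u$, all of whose
ideals are pure, and let $k$ be a countable field. Then
$(G,u)\cong(K_0(R),[R])$ for some countable unit-regular
$k$-algebra~$R$.
\end{theorem}

\begin{proof}
Replacing $k$ by a rational function field over it, we may assume that
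$k$ is infinite. Start with the approximation $(\cV,\ZZ,n\mapsto nu)$,
where the identity functor has multiplicity~$u$. We build a sequence of
successive extensions $(\cA_n,H_n,\varphi_n)$. By the usual
bookkeeping, we can arrange that each of the following countably many
tasks is performed at some step, objects being replaced by their images
in the current category.
\begin{itemize}
\item[(a)] For $g\in G^+$, apply Lemma~\ref{L:Value}.
\item[(b)] For subobjects $B_1$, $B_2$ of an object~$E$ of
some~$\cA_n$, put $[B_1]$ and $[B_2]$ into the current subgroup, by
Lemma~\ref{L:Enlarge}. If they then have the same value, apply
Lemma~\ref{L:Complement}.
\end{itemize}
Let $\cA$ be the direct limit of the~$\cA_n$. It is a countable abelian
category, and each of its morphisms, subobjects, and short exact
sequences comes, up to isomorphism, from some~$\cA_n$.

The class of each object~$X$ eventually belongs to~$H_n$. From then on,
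$\varphi_n[X]$ is a constant element $\delta(X)$ of~$G^+$. The
function~$\delta$ is additive on the short exact sequences of~$\cA$. By
(a), its range is~$G^+$. By (b),
 \begin{equation}\label{Eq:Persp}
 \text{subobjects }B_1,B_2\subseteq E\text{ with }
 \delta(B_1)=\delta(B_2)\text{ have a common complement}.
 \end{equation}
Taking $B_1=B_2$, we see that all subobjects are direct summands. Taking
$E=B_1\oplus B_2$, we see that objects with the same value are
isomorphic. So $\delta$ is an isomorphism from the monoid of isomorphism
classes of objects of~$\cA$ onto~$G^+$.

Let $U$ be an object with $\delta(U)=u$, and put $R=\End U$. Since
kernels and images are direct summands, $R$ is regular. Since $u$ is an
order-unit, each object is a direct summand of a power of~$U$. Hence
$\Hom(U,-)$ is an equivalence between $\cA$ and the category of finitely
generated projective right $R$-modules, and
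$(V(R),[R])\cong(G^+,u)$. This monoid is cancellative, so $R$ is
unit-regular \cite[Theorem~4.5]{VNRR}. Its group of differences
is~$G$.
\end{proof}

A nonzero regular ring is simple if{f} each nonzero finitely generated
projective module is a generator. For a unit-regular ring~$R$, this
means that $K_0(R)$ is simple. As $K_0$ of any unit-regular ring is a
Riesz group \cite[Theorems~2.8 and~4.5]{VNRR}, we obtain the countable
simple case of Goodearl's problem.

\begin{corollary}\label{C:Simple}
A countable partially ordered abelian group with order-unit is
isomorphic to $(K_0(R),[R])$, for some simple unit-regular ring~$R$,
if{f} it is a simple Riesz group.
\end{corollary}

In the proof of Theorem~\ref{T:Main}, $\bL(R)$ is isomorphic to the
lattice of subobjects of~$U$. So \eqref{Eq:Persp} gives the following
counterpart to von~Neumann's Dimension Theorem.

\begin{corollary}\label{C:Lattice}
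Let $(G,u)$ be as in Theorem~\textup{\ref{T:Main}}. Then there are a
countable coordinatizable complemented modular lattice~$L$ and a map
$\delta$ from $L$ onto the interval $[0,u]$ of~$G$, such that
$\delta(x\vee y)=\delta(x)+\delta(y)$ whenever $x\wedge y=0$, and
$\delta(x)=\delta(y)$ if{f} $x$ and $y$ are perspective.
\end{corollary}

A monoid is \emph{conical} if $a+b=0$ implies that $a=0$. A nonzero
conical monoid is \emph{simple} if every element is a summand of a
multiple of every nonzero element. A monoid is \emph{separative} if
$2a=a+b=2b$ implies that $a=b$.

\begin{corollary}\label{C:Sep}
Every countable simple separative conical refinement monoid~$M$ is
isomorphic to $V(R)$ for some simple regular ring~$R$.
\end{corollary}

\begin{proof}
If $M$ is cancellative, it is the positive cone of a simple Riesz group,
and Corollary~\ref{C:Simple} applies. In any case, the semigroup
$M^*=M\setminus\{0\}$ is cancellative, by \cite[Lemma~2.1]{AGOP}. So if
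$M$ is not cancellative, then $a+c=c$ for some $a$, $c\in M^*$. It
follows that $a$ is a neutral element of~$M^*$. Each element of~$M^*$ is
a summand of $na=a$ for some~$n$, so $M^*$ is a group. By
\cite[Corollary~2.2 and Theorem~8.4]{AGP02}, every monoid obtained by
adjoining a new zero to a countable abelian group is $V(R)$ for some
purely infinite simple regular ring~$R$.
\end{proof}

\section{Open problems}\label{S:Pbs}

Purity enters the construction only through Lemma~\ref{L:Complement}.
Its main role there is to let us regroup finitely many representations
into balanced ones, with multiplicities in~$G$.

\begin{problem}
Is every countable Riesz group with order-unit isomorphic to $K_0$ of a
unit-regular ring?
\end{problem}

Our bookkeeping requires both the field and the group to be countable.
For unperforated groups, the field may be arbitrary and the group may
have $\aleph_1$ elements \cite{GoHa86}.

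\begin{problem}
Which countable simple Riesz groups are isomorphic to $K_0$ of a
unit-regular algebra over an uncountable field?
\end{problem}

\begin{problem}
Does Corollary~\ref{C:Simple} hold for groups of
cardinality~$\aleph_1$?
\end{problem}

\end{document}
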